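\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cn}{\mathbb{C}^n}
\newcommand{\ber}{L_a^2}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Sch}{\mathcal{C}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\ep}{\epsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\begin{document}

\title[Essential Normality and the $\bar\partial$-Neumann Problem]{Essential Normality, the $\bar\partial$-Neumann Problem and Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
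\maketitle

\begin{abstract}
We show that the Bergman module of a bounded pseudoconvex domain in $\cn$ is essentially normal if and only if the $\db$-Neumann operator $N_1$ is compact. This answers a question of Fu and Straube, and the corresponding statement is proved in every form degree. For $p>n$, the Schatten $p$-norm of $N_1$ is shown to be comparable to that of the cross commutators of the module, with constants independent of the domain. When the boundary is smooth, we prove that the eigenvalue counting function of the $\db$-Neumann Laplacian on $(0,q)$-forms grows polynomially if and only if the boundary has finite $q$-type. This extends a theorem of Fu from $\CC^2$ to all dimensions and degrees. In particular, a smooth bounded pseudoconvex domain has finite type exactly when its Bergman module is $p$-essentially normal for some $p<\infty$.
\end{abstract}

\section{Introduction}

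Let $\Omega\subset\cn$ be a bounded pseudoconvex domain, and let $\ber(\Omega)$ be the space of square integrable holomorphic functions on $\Omega$. The multiplication operators $M_{z_1},\cdots,M_{z_n}$ make $\ber(\Omega)$ a Hilbert module over the polynomial ring. Collect their cross commutators in the operator matrix
\[
\Gamma_\Omega=\big([M_{z_j}^*,M_{z_k}]\big)_{k,j=1}^n .
\]
The module is \emph{essentially normal} if $\Gamma_\Omega$ is compact, and \emph{$p$-essentially normal} if $\Gamma_\Omega$ lies in the Schatten class $\Sch_p$.

For $1\leq q\leq n$, let $\Box_q=\db\db^*+\db^*\db$ be the $\db$-Neumann Laplacian on $(0,q)$-forms and let $N_q$ be its inverse. Write $A_q^2$ for the square integrable $(0,q)$-forms with holomorphic coefficients. We restrict the canonical solution operator of $\db$ to this space:
\[
H_q=\db^*N_q|_{A_q^2}.
\]
If $P$ is the Bergman projection, then $H_1(\sum h_jd\bar z_j)=\sum(I-P)\bar z_jh_j$. Thus $H_1$ is the row of Hankel operators with symbols $\bar z_j$, and $H_1^*H_1=\Gamma_\Omega$. Compactness of $N_1$ therefore implies essential normality (cf. \cite{CD}\cite{FS01}). Fu and Straube \cite{FS01} asked about the converse. We state their question for all degrees.

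\medskip
\noindent\textbf{Question 1:} Does compactness of $H_q$ imply compactness of $N_q$? In particular, is $N_1$ compact whenever $\ber(\Omega)$ is essentially normal?
\medskip

If the boundary is smooth and of finite type, Catlin's subelliptic estimate \cite{Cat87} puts $N_q$ in a Schatten class. Fu \cite{Fu} proved the converse in $\CC^2$, so that in two variables one can ``hear'' finite type. His work leaves the following question in higher dimensions.

\medskip
\noindent\textbf{Question 2:} Suppose $\partial\Omega$ is smooth and the number of eigenvalues of $\Box_q$ below $\lambda$ grows at most polynomially in $\lambda$. Is $\partial\Omega$ of finite $q$-type?
\medskip

The earlier results that we know of fall into three groups. The first group answers Question 1 for particular domains. It has a positive answer on convex domains by Fu and Straube \cite{FS98}, and on smooth Hartogs domains in $\CC^2$ by \c{S}ahuto\u{g}lu and Zeytuncu \cite{SZ}. In both cases the proof passes through a geometric or potential theoretic description of compactness. No such description is available in general; see \cite{NoP} for the failure of Catlin's property $(P)$ to be one.

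The second group concerns general domains. \c{C}elik and \c{S}ahuto\u{g}lu showed that the answer to Question 1 can be negative without pseudoconvexity \cite{CS12}. They also proved, for $q\geq1$, that $N_{q+1}$ is compact if the Hankel operators are compact on all $\db$-closed $(0,q)$-forms \cite{CS14}. The case $q=0$, which is the case of the Bergman module, was left open. \c{S}ahuto\u{g}lu \cite{Sah} proved that compactness of a Hankel operator passes to the intersection of $\Omega$ with a ball. His weighted approximation argument is the closest precursor of our Lemma \ref{lem: decomposition}.

The third group concerns Schatten classes. Krantz, Li and Rochberg \cite{KLR} related Schatten class Hankel operators to the boundary geometry of domains already known to be of finite type; see also \cite{GS}. In $\cn$, Fu \cite{Fu} showed that the hypothesis of Question 2, for any $q\leq n-1$, implies finite $(n-1)$-type. This is the weakest of the finite type conditions, and it answers the question only for $q=n-1$.

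We answer both questions affirmatively. The first two theorems need no boundary regularity.

\begin{thm}\label{thm: compact}
Suppose $\Omega\subset\cn$ is a bounded pseudoconvex domain and $1\leq q\leq n$. Then $N_q$ is compact if and only if $H_q$ is compact. In particular, $\ber(\Omega)$ is essentially normal if and only if $N_1$ is compact.
\end{thm}

\begin{thm}\label{thm: Schatten}
For $n<p\leq\infty$ there is a constant $C$, depending only on $n$ and $p$, such that for every bounded pseudoconvex domain $\Omega\subset\cn$,
\[
\|\Gamma_\Omega\|_p\leq\|N_1\|_p\leq C\|\Gamma_\Omega\|_p .
\]
Here $\|\cdot\|_\infty$ is the operator norm. The same inequalities hold for the essential norms. In particular, for $n<p<\infty$, $\ber(\Omega)$ is $p$-essentially normal if and only if $N_1\in\Sch_p$.
\end{thm}

\begin{rem}\label{rem: Weyl}
Weyl's law, applied to forms supported in a ball inside $\Omega$, shows that $N_q$ never belongs to $\Sch_n$. So Theorem \ref{thm: Schatten} covers every Schatten class to which $N_1$ can belong.
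\end{rem}

\begin{thm}\label{thm: type}
Suppose $\Omega\subset\cn$ is a bounded pseudoconvex domain with smooth boundary and $1\leq q\leq n-1$. The following are equivalent.
\begin{itemize}
\item[(1)] Every point of $\partial\Omega$ has finite $q$-type.
\item[(2)] $N_q\in\Sch_p$ for some $p<\infty$, i.e., the eigenvalue counting function of $\Box_q$ has at most polynomial growth.
\item[(3)] $H_q\in\Sch_p$ for some $p<\infty$.
\end{itemize}
If $N_q\in\Sch_p$, then the $q$-type is at most $4p$ at every boundary point. In particular, $\partial\Omega$ has finite D'Angelo type if and only if $\ber(\Omega)$ is $p$-essentially normal for some $p<\infty$.
\end{thm}

Our method is adapted from the work of Y. Wang \cite{Wang} on the Arveson-Douglas Conjecture. (That conjecture, which concerns submodules on the ball, has since been proved \cite{BD}\cite{DFT}. We do not use it.) Wang covers the ball by sets of bounded overlap and decomposes a function approximately on each set. She then continues the pieces to the whole ball with polynomial control, and obtains a global decomposition up to a small error and a finite rank operator. We apply this scheme to the eigenforms of $\Box_q$. The covering sets are Euclidean balls whose radius is determined by the eigenvalue, the pieces belong to $A_q^2$, and the polynomial control comes from H\"ormander's estimate.

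Section \ref{sec: prelim} collects the results that we quote. In Section \ref{sec: decomposition} we construct the decomposition and prove Theorem \ref{thm: compact}. Section \ref{sec: decay} contains a decay estimate that holds up to finite rank. We combine it with the decomposition in Section \ref{sec: Schatten} to prove Theorem \ref{thm: Schatten}. Theorem \ref{thm: type} is proved in Sections \ref{sec: translation} and \ref{sec: type}. An elementary approximation lemma is placed in the Appendix.

\section{Preliminaries}\label{sec: prelim}

We write $A\lesssim B$ for $A\leq CB$. Through Section \ref{sec: Schatten}, such constants depend only on $n$. The diameter of $\Omega$ is denoted by $d_\Omega$.

\subsection{The $\db$-Neumann Operator}
Let $L^2_q$ be the space of $(0,q)$-forms on $\Omega$ with $\|u\|^2=\sum_J\int_\Omega|u_J|^2<\infty$, the sum being over increasing multi-indices. Put
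\[
\Dom_q=\mathrm{Dom}(\db)\cap\mathrm{Dom}(\db^*)\subset L^2_q,\qquad Q(u)=\|\db u\|^2+\|\db^*u\|^2,\qquad S_q=\db^*N_q .
\]
Multiplication by a Lipschitz function on $\cn$ preserves $\Dom_q$. The next lemma holds on every bounded pseudoconvex domain \cite[Chapter 2]{Str}.

\begin{lem}\label{lem: basic}
\begin{itemize}
\item[(1)] $\|N_q\|\leq e\,d_\Omega^2$.
\item[(2)] If $\alpha\in L^2_q$ is $\db$-closed, then $\db S_q\alpha=\alpha$ and $\|S_q\alpha\|^2=\la N_q\alpha,\alpha\ra$.
\item[(3)] If $f\in L^2(\Omega)$ and $\db f\in L^2_1$, then $Pf=f-S_1\db f$.
\item[(4)] If $u\in\Dom_q$, then each $\db u_J$ is in $L^2_1$, and $\sum_J\|\db u_J\|^2\leq Q(u)$.
\end{itemize}
\end{lem}

Forms in $A_q^2$ are $\db$-closed. So by (2), $H_q^*H_q$ is the compression of $N_q$ to $A_q^2$.

\subsection{Counting Functions}
For $\ep>0$, let $E_q(\ep)$ be the spectral subspace of $\Box_q$ for $[0,\ep^{-2}]$, and let $F_q(\ep)\subset A^2_q$ be the spectral subspace of $H_q^*H_q$ for $[\ep^2,\infty)$. Define
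\[
\nu_q(\ep)=\dim E_q(\ep),\qquad\mu_q(\ep)=\dim F_q(\ep).
\]
Infinite values are allowed. By the min-max principle and Lemma \ref{lem: basic} (1),
\begin{equation}\label{eqn: minmax}
\mu_q(\ep)\leq\nu_q(\ep),\qquad\text{and}\qquad\nu_q(\ep)=0\ \text{ for }\ep>2d_\Omega .
\end{equation}
The operator $N_q$ is compact if and only if $\nu_q(\ep)<\infty$ for all $\ep>0$, and
\begin{equation}\label{eqn: trace}
\|N_q\|_p^p=2p\int_0^\infty\nu_q(\ep)\ep^{2p-1}d\ep,\qquad 0<p<\infty .
\end{equation}
The same statements hold for $H_q^*H_q$ and $\mu_q$.

\subsection{Two Existence Theorems}
The first is \cite[Theorem 4.4.2]{Hor}, after a translation and a dilation.

\begin{thm}\label{thm: Hormander}
Let $a\in\cn$, $\rho>0$, $k\geq2$ and $\omega_a(z)=1+|z-a|^2/\rho^2$. For every $\db$-closed $\alpha\in L^2_1$ there is a solution of $\db v=\alpha$ with
\[
\int_\Omega|v|^2\omega_a^{-k}\leq\rho^2\int_\Omega|\alpha|^2\omega_a^{2-k}.
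\]
\end{thm}

We always take the solution of least weighted norm, which is linear in $\alpha$.

\begin{thm}[\cite{OT}]\label{thm: OT}
Let $\ell$ be an affine complex line. Every $F\in\ber(\Omega\cap\ell)$ extends to some $f\in\ber(\Omega)$ with $\|f\|\leq C\|F\|$, where $C$ depends only on $n$ and $d_\Omega$.
\end{thm}

\subsection{Finite Type}
Suppose $\partial\Omega$ is smooth. Fix a defining function $r\in C^\infty(\cn)$ that equals $1$ outside a compact set. We write $z=(z',z'')\in\CC^q\times\CC^{n-q}$.

\begin{defn}\label{defn: family}
A \emph{$q$-dimensional family of order $\eta$} consists of a sequence of numbers $t\to0$ and complex manifolds $X_t\subset\cn$ with the following properties.
\begin{itemize}
\item[(1)] After a translation and a unitary change of coordinates, both depending on $t$,
\[
X_t=\{(z',g(z')):|z'|<t\},
\]
where $g$ is holomorphic, $g(0)=0$, $dg(0)=0$ and $|dg|\leq1$.
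\item[(2)] $|r|\leq Ct^\eta$ on $X_t$, with $C$ independent of $t$.
\end{itemize}
\end{defn}

These are Catlin's families of manifolds of diameter $t$ \cite{Cat83}. The inverse function theorem puts his families in this form, after $t$ is multiplied by a constant. By the \emph{$q$-type} at $z_0\in\partial\Omega$ we mean Catlin's invariant $D_q(z_0)$. For $q=1$ it is the type of D'Angelo \cite{DA}. We use only the following two properties. The second is the step by which the necessity of finite type for subellipticity is reduced to \cite{Cat83}; see \cite[Section 3]{Cat87}.

\begin{thm}[\cite{Cat87}]\label{thm: Catlin}
\begin{itemize}
\item[(1)] If $D_q$ is finite at every boundary point, then there are $s>0$ and $C$ such that $\|u\|_{W^s(\Omega)}^2\leq CQ(u)$ for all $u\in\Dom_q$.
\item[(2)] If $D_q(z_0)>\eta$ for some $z_0\in\partial\Omega$, then there is a $q$-dimensional family of order $\eta$.
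\end{itemize}
\end{thm}

For $q=1$, part (2) can be seen directly. Take a holomorphic curve $\gamma$ such that $\gamma-z_0$ vanishes to order $a$ at $0$ and $r\circ\gamma$ vanishes to order at least $\eta a$. For a small fixed $c>0$ and $x\downarrow0$, the image of the disc $|\zeta-x|<cx$ contains a graph as above with $t$ comparable to $x^a$.

\section{Local Decompositions and Essential Normality}\label{sec: decomposition}

For $\rho>0$, let $\Lambda=\frac{\rho}{\sqrt{2n}}\mathbb{Z}^{2n}\subset\cn$. Every point is within $\rho/2$ of $\Lambda$, and the overlap of the balls $B(a,3\rho)$, $a\in\Lambda$, is bounded in terms of $n$. Fix a smooth partition of unity $\{\chi_a\}_{a\in\Lambda}$ with $\chi_a\geq0$ supported in $B(a,\rho)$ and $|\nabla\chi_a|\lesssim\rho^{-1}$.

\begin{lem}\label{lem: decomposition}
There are an integer $k\geq2$ and $c_0\in(0,1]$, depending only on $n$, with the following property. Let $\ep>0$ and $\rho=c_0\ep$. Then there are linear maps $E_q(\ep)\to A^2_q$, $u\mapsto h_a$, for $a\in\Lambda$, such that
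\begin{itemize}
\item[(1)] $h_a=0$ unless $B(a,3\rho)$ meets $\Omega$;
\item[(2)] $\|u-\sum_a\chi_ah_a\|\leq\frac14\|u\|$;
\item[(3)] $\sum_a\int_\Omega|h_a|^2\omega_a^{-k}\lesssim\|u\|^2$.
\end{itemize}
\end{lem}

\begin{proof}
Choose smooth functions $0\leq\tau_a\leq1$, supported in $B(a,3\rho)$ and equal to $1$ on $B(a,2\rho)$, with $|\nabla\tau_a|\lesssim\rho^{-1}$. For each coefficient $u_J$ of $u\in E_q(\ep)$, solve
\[
\db v_{a,J}=\db(\tau_au_J)
\]
by Theorem \ref{thm: Hormander}. Let $v_a$ be the form with coefficients $v_{a,J}$, and put $h_a=\tau_au-v_a$. Then $h_a\in A^2_q$ depends linearly on $u$, and (1) holds.

We have $\omega_a\geq1$ everywhere and $\omega_a\geq5$ where $\db\tau_a\neq0$. Hence, with a constant independent of $k$,
\[
\int_\Omega|v_{a,J}|^2\omega_a^{-k}\lesssim\int_{\Omega\cap B(a,3\rho)}\big(\rho^2|\db u_J|^2+5^{-k}|u_J|^2\big).
\]
Sum over $a$ and $J$. By the bounded overlap, Lemma \ref{lem: basic} (4) and the inequality $Q(u)\leq\ep^{-2}\|u\|^2$,
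\begin{equation}\label{eqn: va}
\sum_a\int_\Omega|v_a|^2\omega_a^{-k}\leq C_1(c_0^2+5^{-k})\|u\|^2,
\end{equation}
where $C_1$ depends only on $n$. This gives (3).

On the support of $\chi_a$ we have $u-h_a=v_a$ and $\omega_a\leq2$. By convexity and \eqref{eqn: va},
\[
\Big\|u-\sum_a\chi_ah_a\Big\|^2\leq\sum_a\int_\Omega\chi_a|v_a|^2\leq C_1\big(2^kc_0^2+(2/5)^k\big)\|u\|^2 .
\]
Choose first $k$ and then $c_0$ so that the last constant is at most $1/16$. This proves (2).
\end{proof}

The constants $k$ and $c_0$ are now fixed. The next lemma turns a decomposition into a lower bound for $H_q$.

\begin{lem}\label{lem: pairing}
Let $\rho=c_0\ep$. Split $\Lambda$ into disjoint classes $\Lambda_i$ and put $\phi_i=\sum_{a\in\Lambda_i}\chi_a$. Suppose $u\in E_q(\ep)$, $G_i\in A^2_q$ and $\|u-\sum_i\phi_iG_i\|\leq\frac12\|u\|$. Then
\[
\ep^2\|u\|^2\lesssim\sum_i\|H_qG_i\|^2 .
\]
\end{lem}

\begin{proof}
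Since $G_i=\db H_qG_i$ and $\phi_iu\in\Dom_q$,
\[
\frac12\|u\|^2\leq\sum_i|\la\phi_iu,G_i\ra|=\sum_i|\la\db^*(\phi_iu),H_qG_i\ra| .
\]
We have $\sum_i\phi_i^2\leq1$ and $\sum_i|\nabla\phi_i|^2\lesssim\rho^{-2}$. Therefore
\[
\sum_i\|\db^*(\phi_iu)\|^2\lesssim Q(u)+\rho^{-2}\|u\|^2\lesssim\ep^{-2}\|u\|^2 .
\]
The lemma follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{prop}\label{prop: rough}
There are $C,c>0$, depending only on $n$, such that for $0<\ep\leq2d_\Omega$,
\[
\nu_q(\ep)\leq C(d_\Omega/\ep)^{2n}\,\mu_q\big(c\,\ep^{k+1}d_\Omega^{-k}\big).
\]
\end{prop}

\begin{proof}
Put $s=c\,\ep^{k+1}d_\Omega^{-k}$. We may assume $\mu_q(s)<\infty$. At most $C(d_\Omega/\ep)^{2n}$ of the balls $B(a,3\rho)$ meet $\Omega$, and for these $a$ we have $\omega_a\lesssim(d_\Omega/\ep)^2$ on $\Omega$. Suppose $u\in E_q(\ep)$ and $h_a\perp F_q(s)$ for each of them. By Lemma \ref{lem: pairing}, with one point in each class, and Lemma \ref{lem: decomposition} (3),
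\[
\ep^2\|u\|^2\lesssim\sum_a\|H_qh_a\|^2\leq s^2\sum_a\|h_a\|^2\lesssim s^2(d_\Omega/\ep)^{2k}\|u\|^2=c^2\ep^2\|u\|^2 .
\]
If $c$ is small, this forces $u=0$. We have imposed at most $C(d_\Omega/\ep)^{2n}\mu_q(s)$ linear conditions on $u$, so this number bounds $\dim E_q(\ep)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm: compact}}]
By \eqref{eqn: minmax} and Proposition \ref{prop: rough}, $\nu_q$ is finite everywhere if and only if $\mu_q$ is finite everywhere.
\end{proof}

\section{A Decay Estimate}\label{sec: decay}

The following is Agmon's weighted estimate \cite{Agm}, with the spectral gap replaced by finitely many linear conditions.

\begin{lem}\label{lem: decay}
Let $\sigma>0$ and let $\psi:\cn\to\mathbb{R}$ have Lipschitz constant at most $1/\sigma$. Then
\[
\|e^\psi S_q\alpha\|\leq2\sigma\|e^\psi\alpha\|
\]
for all $\alpha$ in a subspace of $L^2_q$ of codimension at most $\nu_q(\sigma)$.
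\end{lem}

\begin{proof}
Put $u=N_q\alpha$ and $U=e^\psi u$. The subspace is defined by the condition $U\perp E_q(\sigma)$. Let $Tu=(\db u,\db^*u)$, so that $Q(u)=\|Tu\|^2$. The condition gives $\|U\|\leq\sigma\|TU\|$.

By the product rule,
\[
e^\psi Tu=TU-ZU,\qquad e^{-\psi}T(e^\psi U)=TU+ZU,
\]
where the first component of $ZU$ is the exterior product of $\db\psi$ with $U$, and the second is minus the corresponding interior product. Pointwise, $|ZU|=|\db\psi||U|=\frac12|\nabla\psi||U|$. Hence $\|ZU\|\leq\frac12\|TU\|$. Since $\Box_qu=\alpha$,
\[
\re\la e^\psi\alpha,U\ra=\re\la Tu,T(e^\psi U)\ra=\|TU\|^2-\|ZU\|^2\geq\frac34\|TU\|^2 .
\]
The left side is at most $\sigma\|e^\psi\alpha\|\|TU\|$. Thus $\|TU\|\leq\frac43\sigma\|e^\psi\alpha\|$, and
\[
\|e^\psi S_q\alpha\|\leq\|TU-ZU\|\leq\frac32\|TU\|\leq2\sigma\|e^\psi\alpha\|.\qedhere
\]
\end{proof}

\section{Schatten Norms}\label{sec: Schatten}

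Proposition \ref{prop: rough} loses powers of $\ep$ because each $h_a$ is used on all of $\Omega$. For $q=1$ we can avoid this. We cut off $h_a$ on a ball whose radius is a large fixed multiple of $\ep$, and add up pieces that are far apart.

\begin{prop}\label{prop: recursion}
There is $C>0$, depending only on $n$, with the following property. For each $R\geq2$ there is $c_R>0$, depending only on $n$ and $R$, such that for all $\ep>0$,
\[
\nu_1(\ep)\leq C(R\log R)^{2n}\big(\nu_1(R\ep)+\mu_1(c_R\ep)\big).
\]
\end{prop}

\begin{proof}
Put $\rho=c_0\ep$, $\sigma=R\ep$ and $L=1+BR\log R$. The constant $B\geq1$ will depend only on $n$, and the implicit constants below do not depend on $B$. Using cosets of a sublattice, split $\Lambda$ into $M\lesssim L^{2n}$ classes $\Lambda_i$, so that distinct points of one class are at least $5L\rho$ apart. Define $\phi_i$ as in Lemma \ref{lem: pairing}. Choose Lipschitz functions $0\leq\kappa_a\leq1$, equal to $1$ on $B(a,L\rho)$ and to $0$ outside $B(a,2L\rho)$, with $|\nabla\kappa_a|\leq\rho^{-1}$.

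For $u\in E_1(\ep)$, let $h_a$ be given by Lemma \ref{lem: decomposition}, and define
\[
g_i=\sum_{a\in\Lambda_i}\kappa_ah_a=\sum_{j=1}^ng_{ij}d\bar z_j,\qquad\alpha_{ij}=\db g_{ij},\qquad G_i=\sum_{j=1}^n(Pg_{ij})d\bar z_j .
\]
The summands of $g_i$ have disjoint supports, and $\omega_a\lesssim L^2$ on the support of $\kappa_a$. By Lemma \ref{lem: decomposition} (3),
\begin{equation}\label{eqn: sizes}
\sum_i\|G_i\|^2\leq\sum_i\|g_i\|^2\lesssim L^{2k}\|u\|^2,\qquad\sum_{i,j}\|\alpha_{ij}\|^2\lesssim\rho^{-2}L^{2k}\|u\|^2 .
\end{equation}
Also $\sum_i\phi_ig_i=\sum_a\chi_ah_a$.

Let $\psi_i=-\dist(\cdot,\Lambda_i)/\sigma$. Then $\psi_i\geq-\rho/\sigma$ on the support of $\phi_i$, and $\psi_i\leq-L\rho/\sigma$ on the support of $\alpha_{ij}$. Require that each $\alpha_{ij}$ belong to the subspace that Lemma \ref{lem: decay} provides for $\psi_i$. This imposes at most $nM\nu_1(R\ep)$ linear conditions on $u$. By Lemma \ref{lem: basic} (3), convexity and \eqref{eqn: sizes},
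\begin{align*}
\Big\|\sum_i\phi_i(g_i-G_i)\Big\|^2&\leq\sum_{i,j}\int_\Omega\phi_i|S_1\alpha_{ij}|^2\leq4\sigma^2e^{-2(L-1)\rho/\sigma}\sum_{i,j}\|\alpha_{ij}\|^2\\
&\lesssim L^{2k}R^{2-2c_0B}\|u\|^2 .
\end{align*}
Since $L\leq2BR^2$ and $R\geq2$, we can fix $B$, independently of $R$, so that the left side is at most $\frac1{16}\|u\|^2$. Then Lemma \ref{lem: decomposition} (2) gives $\|u-\sum_i\phi_iG_i\|\leq\frac12\|u\|$.

Require also that $G_i\perp F_1(c_R\ep)$ for all $i$. This imposes at most $M\mu_1(c_R\ep)$ further conditions. By Lemma \ref{lem: pairing} and \eqref{eqn: sizes},
\[
\ep^2\|u\|^2\lesssim c_R^2\ep^2L^{2k}\|u\|^2 .
\]
If $c_R$ is a small multiple of $L^{-k}$, then $u=0$. Hence $\nu_1(\ep)\leq nM\nu_1(R\ep)+M\mu_1(c_R\ep)$, which proves the proposition.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm: Schatten}}]
The lower bounds for $N_1$ hold because $\Gamma_\Omega$ is a compression of $N_1$. Put $A=C(R\log R)^{2n}$ and iterate Proposition \ref{prop: recursion}. By \eqref{eqn: minmax} the iteration stops, and we obtain
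\begin{equation}\label{eqn: iterated}
\nu_1(\ep)\leq\sum_{j\geq0}A^{j+1}\mu_1(c_RR^j\ep).
\end{equation}
For each $\ep$, only finitely many terms are nonzero.

If $n<p<\infty$, choose $R$ so large that $A\leq\frac12R^{2p}$. By \eqref{eqn: trace} and \eqref{eqn: iterated},
\[
\|N_1\|_p^p\leq\sum_{j\geq0}A^{j+1}(c_RR^j)^{-2p}\|\Gamma_\Omega\|_p^p\leq2Ac_R^{-2p}\|\Gamma_\Omega\|_p^p .
\]
For the remaining cases take $R=2$. If $(c_2\ep)^2>\|\Gamma_\Omega\|$, then the right side of \eqref{eqn: iterated} is zero, so $\|N_1\|\leq\ep^2$. If $(c_2\ep)^2$ exceeds the essential norm of $\Gamma_\Omega$, then the right side is finite, so the essential norm of $N_1$ is at most $\ep^2$. This completes the proof.
\end{proof}

\section{A Translation Lemma}\label{sec: translation}

From now on $\partial\Omega$ is smooth and $1\leq q\leq n-1$. We fix a $q$-dimensional family $\{X_t\}$ of order $\eta$ and a number $\eta'$ with $2\leq\eta'<\eta$, and put
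\[
\delta=t^{\eta'} .
\]
Constants may now depend on $\Omega$, $\eta'$ and the family, but not on $t$, which is always small. Let $e_n$ be the last coordinate vector.

We want to produce about $\delta^{-1/2}$ copies of $X_t$ inside $\Omega$, at depth $\delta$. Ordinary translation is not enough, since the normal to $\partial\Omega$ turns along $X_t$. The remedy is that the angle through which it turns is almost pluriharmonic. For manifolds lying in the boundary this phenomenon is classical \cite{BF}, and a related normalization is used in \cite{Fu}.

\begin{lem}\label{lem: translation}
There are constants $K\geq1$ and $c>0$ with the following property. After a unitary change of the variables $z''$, there is a holomorphic function $\varphi$ on $\{|z'|<t/2\}$, with $\varphi(0)=0$, such that the maps
\[
g_w(z')=g(z')+we^{\varphi(z')}e_n
\]
satisfy the following for $|\im w|\leq\sqrt\delta$.
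\begin{itemize}
\item[(1)] If $\re w=-K\delta$, then $|dg_w|\leq2$, and the graph of $g_w$ lies in $\Omega$ at distance at least $c\delta$ from $\partial\Omega$.
\item[(2)] If $\re w=K\delta$, then $\dist(we_n,\Omega)\geq c\delta$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\gamma(\zeta)=(t\zeta,g(t\zeta))$. We work on the ball $|\zeta|\leq3/4$, where all derivatives of $\gamma$ are $O(t)$ by Cauchy's estimates. The function $r\circ\gamma$ is bounded in every $C^l$ norm and is $O(t^\eta)$. Since $\eta'<\eta$, interpolation gives
\[
\|r\circ\gamma\|_{C^2}\lesssim\delta .
\]
In particular $\partial r/\partial z'(0)=O(\delta/t)$ tends to $0$, whereas $|\partial r(0)|$ is bounded below. After rotating $z''$, we may assume that $\partial r/\partial z_n(0)$ is positive and bounded below. Write
\[
\frac{\partial r}{\partial z_n}\circ\gamma=be^{i\theta} .
\]
Here $b$ is positive, bounded below and bounded in every $C^l$ norm, while $\theta$ is real, vanishes at $0$ and is $O(t)$ in every $C^l$ norm. Taylor's formula gives
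\begin{equation}\label{eqn: Taylor}
\Phi(\zeta,w):=\frac{r(\gamma(\zeta)+we_n)}{b(\zeta)}=\Phi_0(\zeta)+2\re\big(e^{i\theta(\zeta)}w\big)+\Phi_2(\zeta,w),
\end{equation}
where $\|\Phi_0\|_{C^2}\lesssim\delta$, and $\Phi_2$ is bounded in $C^4$ and vanishes to second order on $w=0$.

We claim that the complex Hessian of $\theta$ is $O(\sqrt\delta)$. Fix $\zeta$, a unit vector $\xi\in\CC^q$, and $s=\pm\sqrt\delta$. By the intermediate value theorem, $\Phi$ vanishes at a point $(\zeta,w)$ with $w=e^{-i\theta}(x+is)$ and real $x=O(\delta)$. Let subscripts denote complex derivatives. At this point \eqref{eqn: Taylor} gives
\begin{align*}
\Phi_\xi&=-2s\theta_\xi+O(\delta),&\Phi_w&=e^{i\theta}+O(\sqrt\delta),\\
\Phi_{\xi\bar\xi}&=-2s\theta_{\xi\bar\xi}+O(\delta),&\Phi_{\xi\bar w}&=-i\theta_\xi e^{-i\theta}+O(\sqrt\delta).
\end{align*}
The vector $(\xi,\lambda)$ is annihilated by $\partial\Phi$ when
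\[
\lambda=-\Phi_\xi/\Phi_w=2s\theta_\xi e^{-i\theta}+O(\delta).
\]
The map $(\zeta,w)\mapsto\gamma(\zeta)+we_n$ is holomorphic and $\Omega$ is pseudoconvex. Therefore
\[
0\leq\Phi_{\xi\bar\xi}+2\re(\Phi_{\xi\bar w}\bar\lambda)+\Phi_{w\bar w}|\lambda|^2=-2s\theta_{\xi\bar\xi}+O(\delta).
\]
Here we used that the main term of $\Phi_{\xi\bar w}\bar\lambda$ is $-2is|\theta_\xi|^2$, which is purely imaginary. Taking both signs of $s$ proves the claim.

By Lemma \ref{lem: pluriharmonic}, there is a holomorphic function $\tilde\varphi$ on $|\zeta|<2/3$ with $\tilde\varphi(0)=0$ and $|\theta+\im\tilde\varphi|\lesssim\sqrt\delta$. Since $\sqrt\delta\leq t$, we have $|\im\tilde\varphi|\lesssim t$. Hence $|\tilde\varphi|+|d\tilde\varphi|\lesssim t$ on $|\zeta|\leq1/2$. For such $\zeta$ and $|w|\leq2\sqrt\delta$, \eqref{eqn: Taylor} becomes
\[
\Phi\big(\zeta,we^{\tilde\varphi(\zeta)}\big)=2e^{\re\tilde\varphi(\zeta)}\re w+O(\delta).
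\]
Choose $K$ so that the first term dominates when $\re w=\pm K\delta$, and put $\varphi(z')=\tilde\varphi(z'/t)$. Then $|dg_w|\leq1+O(\sqrt\delta)$. Since $r$ is Lipschitz, (1) and (2) follow.
\end{proof}

\section{Finite Type and Eigenvalue Growth}\label{sec: type}

We keep the notation of Section \ref{sec: translation}. As in \cite{Cat83}\cite{Fu}, we test the $\db$-equation on holomorphic functions that are large at points near the boundary. Lemma \ref{lem: decay} gives a gain beyond all powers of $t$. For this reason we need no precise information on these functions in the directions transverse to $X_t$.

\begin{prop}\label{prop: lower}
For all small $t$ in the family,
\[
\nu_q\big(t/\log^2t\big)\gtrsim t^{-\eta'/2}.
\]
\end{prop}

\begin{proof}
Let $\sigma=t/\log^2t$, and let $m$ be the integer part of $\delta^{-1/2}/(10K)$. We assume $\nu_q(\sigma)<m$ and derive a contradiction.

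First, we construct $m$ holomorphic functions. For $1\leq j\leq m$, put
\[
w_j=-K\delta+10iK\delta j,\qquad F_j(w)=\Big(\frac{2K\delta}{w-w_j-2K\delta}\Big)^2 .
\]
By Lemma \ref{lem: translation} (2), the $F_j$ are holomorphic and uniformly bounded on $\{w:we_n\in\Omega\}$. By Theorem \ref{thm: OT}, there are $f_j\in\ber(\Omega)$ with $f_j(we_n)=F_j(w)$ and $\|f_j\|\lesssim1$. We have $F_l(w_l)=1$ and
\[
\sum_{j\neq l}|F_j(w_l)|=\sum_{j\neq l}\frac1{1+25(j-l)^2}<\frac12 .
\]
Thus if $f=\sum c_jf_j$ and $\max_j|c_j|=|c_l|=1$, then
\begin{equation}\label{eqn: f}
|f(w_le_n)|\geq\frac12,\qquad\|f\|\lesssim m .
\end{equation}

Next, we solve a $\db$-equation. The form
\[
\alpha=f\cdot\mathbf{1}_{\{|z'|<t/8\}}\,d\bar z_1\wedge\cdots\wedge d\bar z_q
\]
is $\db$-closed and depends linearly on $(c_1,\cdots,c_m)$. Apply Lemma \ref{lem: decay} with $\psi=(|z'|-t/8)/\sigma$. Since $\nu_q(\sigma)<m$, we can choose the $c_j$, with $\max|c_j|=1$, so that $\alpha$ belongs to the subspace of that lemma. Put $v=S_q\alpha$. Then $\db v=\alpha$. Since $\psi\leq0$ on the support of $\alpha$,
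\begin{equation}\label{eqn: v small}
\|v\|_{L^2(\Omega\cap\{|z'|\geq t/4\})}\leq2\sigma e^{-t/(8\sigma)}\|f\|\lesssim m\,e^{-(\log^2t)/8}.
\end{equation}

Finally, we integrate over a thin neighborhood of one translate of $X_t$. Take $l$ as in \eqref{eqn: f}. By Lemma \ref{lem: translation} (1),
\[
Y(z',y)=(z',g_{w_l}(z')+y),\qquad|z'|<t/2,\quad|y|<c\delta,
\]
is a biholomorphism onto an open subset of $\Omega$. Its Jacobian determinant is $1$, its differential is bounded, and $Y(0,0)=w_le_n$. Choose a smooth function $\kappa(z')$, supported in $|z'|<t/2$ and equal to $1$ on $|z'|\leq t/4$, with $|\nabla\kappa|\lesssim t^{-1}$. Choose a smooth radial function $\vartheta(y)$ of integral $1$, supported in $|y|<c\delta$, with $|\vartheta|\lesssim\delta^{-2(n-q)}$. Consider the compactly supported $(n,n-q)$-form
\[
\Theta=\kappa(z')\vartheta(y)\,dz'\wedge dy\wedge d\bar y ,
\]
where $dz'$, $dy$ and $d\bar y$ denote the products of the coordinate differentials. The form $\db\Theta$ involves only derivatives of $\kappa$, so it is supported in $|z'|\geq t/4$. The mean value property of $f\circ Y$, integration by parts, \eqref{eqn: f} and \eqref{eqn: v small} give
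\[
t^{2q}\lesssim\Big|\int Y^*\alpha\wedge\Theta\Big|=\Big|\int Y^*v\wedge\db\Theta\Big|\lesssim t^{-1}\delta^{-2(n-q)}m\,e^{-(\log^2t)/8}.
\]
Since $\delta=t^{\eta'}$ and $m\leq\delta^{-1/2}$, the right side tends to $0$ faster than any power of $t$. This is the required contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm: type}}]
By \eqref{eqn: trace}, (2) says that $\nu_q(\ep)$ is bounded by a power of $1/\ep$ as $\ep\to0$, and (3) says the same of $\mu_q(\ep)$. So they are equivalent by \eqref{eqn: minmax} and Proposition \ref{prop: rough}.

Assume (1). By Theorem \ref{thm: Catlin} (1), $N_q^{1/2}$ maps $L^2_q$ boundedly into the forms with coefficients in $W^s(\Omega)$. The embedding $W^s(\Omega)\to L^2(\Omega)$ belongs to a Schatten class. This proves (2).

Now suppose $N_q\in\Sch_p$. Then $p>n$ by Remark \ref{rem: Weyl}, and $\nu_q(\sigma)\leq\|N_q\|_p^p\,\sigma^{-2p}$ for all $\sigma>0$. If $D_q(z_0)>4p$ at some boundary point, choose $4p<\eta'<\eta<D_q(z_0)$. By Theorem \ref{thm: Catlin} (2) and Proposition \ref{prop: lower},
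\[
t^{-\eta'/2}\lesssim t^{-2p}|\log t|^{4p}
\]
along a sequence $t\to0$, which is impossible. Hence $D_q\leq4p$ everywhere, and (1) holds.

The last assertion is the case $q=1$, because $H_1^*H_1=\Gamma_\Omega$.
\end{proof}

\section{Concluding Remarks}

Our results let one pass from the operator theory of $\ber(\Omega)$ to regularity theory. Suppose $\partial\Omega$ is smooth. If $\ber(\Omega)$ is essentially normal, then by Theorem \ref{thm: compact} and the theorem of Kohn and Nirenberg \cite{KN}, $N_1$ preserves smoothness up to the boundary. Hence so does the Bergman projection. If $\ber(\Omega)$ is $p$-essentially normal for some $p>n$, then by Theorems \ref{thm: Schatten} and \ref{thm: type} the type is at most $4p$, and a subelliptic estimate holds.

We do not claim that the constant $4$ is optimal. Also, the proof of Proposition \ref{prop: recursion} uses $N_1$ to correct the coefficients of a form. For $q\geq2$ we have only Proposition \ref{prop: rough}, which changes the Schatten exponent. This leaves the following problem.

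\medskip
\noindent\textbf{Question}: For $q\geq2$, what is the best relation between the Schatten exponents of $H_q$ and $N_q$?

\section{Appendix}

For completeness we prove the form of the $\partial\db$-lemma used in Section \ref{sec: translation}.

\begin{lem}\label{lem: pluriharmonic}
Let $\theta$ be a smooth real function on $\{\zeta\in\CC^q:|\zeta|\leq3/4\}$, with $\theta(0)=0$, whose complex Hessian has norm at most $\beta$. Then there is a holomorphic function $\tilde\varphi$ on $|\zeta|<2/3$ such that $\tilde\varphi(0)=0$ and $|\theta+\im\tilde\varphi|\leq C\beta$, where $C$ depends only on $q$.
\end{lem}

\begin{proof}
The homotopy formula in the Poincar\'e lemma gives a real $1$-form $\lambda$ with $d\lambda=i\partial\db\theta$ and $|\lambda|\lesssim\beta$. Its $(0,1)$-part is $\db$-closed. By Theorem \ref{thm: Hormander}, there is a solution of $\db v=\lambda^{0,1}$ on the ball with $\|v\|_{L^2}\lesssim\beta$. The interior estimate $|v|\lesssim\|v\|_{L^2}+\sup|\db v|$ gives $|v|\lesssim\beta$ on $|\zeta|<2/3$. Now
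\[
i\partial\db\theta=d(\db v+\partial\bar v)=2i\partial\db\,\im v .
\]
So $\theta-2\im(v-v(0))$ is pluriharmonic and vanishes at $0$. It therefore equals $-\im\tilde\varphi$ for a holomorphic function $\tilde\varphi$ with $\tilde\varphi(0)=0$.
\end{proof}

\end{document}
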